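\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Stochastic integral representation of the self-repelling Brownian polymer and the $t^{4/3}$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the one-dimensional self-repelling Brownian polymer, started from its stationary environment, has mean square displacement of exact order $t^{4/3}$. This holds for every short-range positive definite interaction with positive integral. It confirms the order conjectured by Tarr\`es, T\'oth and Valk\'o, whose bounds were $t^{5/4}$ and $t^{3/2}$. The proof rests on a representation of the displacement by forward and backward It\^o integrals, obtained by Gaussian integration by parts with respect to an independent copy of the environment.
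\end{abstract}

\section{Introduction}

Let $V:\R\to\R$ be a Lipschitz, positive definite function such that
\begin{equation}\label{hyp}
m:=\int_\R V(x)dx>0,\qquad \|V\|:=\int_\R|V(x)|dx+\sup_{|x|\ge1}|x|^3|V(x)|<\infty .
\end{equation}
Let $B$ be a standard Brownian motion, and let $\omega=\{\omega(x),x\in\R\}$ be an independent centered stationary Gaussian process with covariance $V$. The self-repelling Brownian polymer \cite{NRW,DR}, in the stationary version of \cite{TTV}, is the solution of
\begin{equation}\label{sde}
X_t=B_t+\int_0^t\left(\omega(X_s)-\int_0^sV'(X_s-X_u)du\right)ds .
\end{equation}
By Girsanov's theorem this equation has a unique weak solution. The process $X$ is pushed down the slope of its own smoothed occupation measure, and $\omega$ is the force field present at time zero. Our main result determines how fast $X$ spreads.

\begin{theorem}\label{thm1}
There are constants $0<c<C<\infty$, depending only on $m$ and on an upper bound for $\|V\|$, such that for all $t\ge1$
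\begin{equation}\label{main}
\E|X_t|\ge c\,t^{2/3}\qquad\text{and}\qquad \E\Big(\sup_{s\le t}X_s^2\Big)\le C\,t^{4/3}.
\end{equation}
In particular, $c^2t^{4/3}\le\E(X_t^2)\le Ct^{4/3}$.
\end{theorem}

\begin{corollary}\label{cor}
The processes $\{T^{-2/3}X_{Tt},t\ge0\}$ are tight in $C([0,\infty))$ as $T\to\infty$, and every limit satisfies (\ref{main}) for all $t>0$. Moreover, almost surely,
\[
\lim_{t\to\infty}\frac{\log\sup_{s\le t}|X_s|}{\log t}=\frac23 .
\]
\end{corollary}

The polymer is closely related to the $L^2$ modulus of continuity of the Brownian local time, $G_t(h)=\int_\R(L_t(x+h)-L_t(x))^2dx$. Motivated by a polymer Hamiltonian, Chen, Li, Marcus and Rosen \cite{CLMR} proved a central limit theorem for $G_t(h)$. Hu and Nualart \cite{HN} then showed that its fluctuations are carried by the martingale
\[
\int_0^t\left(\int_0^r\big(I_{[0,h]}(B_r-B_u)-I_{[0,h]}(B_u-B_r)\big)du\right)dB_r .
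\]
The integrand is the self-interaction term of (\ref{sde}) for the kernel $V(x)=(h-|x|)^+$, which satisfies (\ref{hyp}). Thus \cite{HN} describes this martingale under the Wiener measure, whereas Theorem \ref{thm1} describes the motion that it generates through a Girsanov change of measure.

The exponent $2/3$ was predicted in the physics literature on the ``true'' self-avoiding walk \cite{APP,Pi}. It has been established for special nearest-neighbor lattice models, whose local times satisfy a Ray--Knight theorem \cite{T,TV}. The corresponding continuum object is the true self-repelling motion of T\'oth and Werner \cite{TW}. An interaction $V$ of positive range destroys the Markov property in space on which these results depend. For smooth, rapidly decreasing $V$ with $m>0$, Tarr\`es, T\'oth and Valk\'o \cite{TTV} found the stationary Gaussian law of the environment and proved that, for small $\lambda$,
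\[
c\lambda^{-9/4}\le\int_0^\infty e^{-\lambda t}\,\E(X_t^2)\,dt\le C\lambda^{-5/2}.
\]
These bounds correspond to $t^{5/4}$ and $t^{3/2}$, and the conjectured order was $t^{4/3}$. To our knowledge they were the best available for (\ref{sde}). Theorem \ref{thm1} proves the conjecture, at each fixed time and with no logarithmic loss.

The constants in (\ref{main}) are uniform over the kernels $h^{-1}V(\cdot/h)$, $0<h\le1$. Hence the same bounds hold for any weak limit as $h\to0$, that is, when the drift is the gradient of the local time itself. We do not identify the limits in Corollary \ref{cor}, which are expected to be multiples of the true self-repelling motion, and we do not treat the non-stationary initial condition $\omega=0$.

The idea of the proof is the following. For a diffusion in a fixed potential, the scale function turns the position into a martingale (see, for instance, \cite{Br}). Here the potential grows under the polymer, and this creates an extra drift. We add to the potential an independent copy $W$ of its initial value, form a normalized scale function of the sum, and average over $W$. Gaussian integration by parts in $W$ then cancels the extra drift, up to a spatial derivative. As in \cite{LZ}, this derivative contributes a forward and a backward It\^o integral. The size of the integrands is obtained from an energy identity. The independent copy is suggested by the Ray--Knight picture of \cite{T,TW}, but we use no Markov property in the space variable.

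Section 2 contains the stochastic integral representation of $X_t$. In Section 3 we estimate its terms and deduce Theorem \ref{thm1} and Corollary \ref{cor}.

\section{Stochastic integral representation of the polymer}

Until Step 5 of Section 3 we assume in addition that $V$ is smooth, with bounded derivatives. Then $\omega$ has smooth paths of at most logarithmic growth, and (\ref{sde}) has a unique strong solution. The constants $c,C$ depend only on $m$ and on an upper bound for $\|V\|$, and $\|\cdot\|_n$ is the norm of $L^n(\Omega)$. Set
\[
\phi(x)=-\int_0^x\omega(y)dy,\qquad \Lambda_s(x)=\int_0^sV(x-X_u)du,\qquad \phi_s=\phi+\Lambda_s ,
\]
and $\omega_s=-\phi_s'$. Equation (\ref{sde}) becomes $dX_s=dB_s+\omega_s(X_s)ds$. Since $\E(\phi(x)-\phi(y))^2\le\|V\|\,|x-y|$, the standard bounds for Gaussian suprema give
\begin{equation}\label{gauss}
P\Big(\sup_{|u|\le\ell}|\phi(x+u)-\phi(x)|>b\sqrt\ell\Big)\le Ce^{-cb^2},\qquad \ell,b>0 .
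\end{equation}
We also use the functions
\[
\Theta(u)=\int_0^uV(y)dy,\qquad \sigma(u)=\frac m2\,\mathrm{sgn}(u)-\Theta(u),\qquad \tau(u)=\int_{|u|}^\infty|V(y)|dy .
\]
They satisfy $|\sigma(u)|\le\tau(u)\le C(1+|u|)^{-2}$.

The first lemma expresses the stationarity and the Yaglom reversibility found in \cite{TTV}. We include a direct proof.

\begin{lemma}\label{rev}
Fix $t>0$, and put $\hat\omega=-\omega_t(X_t+\cdot)$ and $\hat X_s=X_{t-s}-X_t$ for $0\le s\le t$. Then $(\hat\omega,\hat X)$ has the same law as $(\omega,X|_{[0,t]})$. In particular, $\omega_t(X_t+\cdot)$ has the law of $\omega$, and $X$ has stationary increments.
\end{lemma}

\begin{proof}
Let $P_0$ be the measure under which $\omega$ has its Gaussian law and $X$ is an independent Brownian motion. The law of the polymer has density
\begin{equation}\label{girs}
\mathcal E(\omega,X)=\exp\Big(\int_0^t\omega_s(X_s)dX_s-\frac12\int_0^t\omega_s(X_s)^2ds\Big)
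\end{equation}
with respect to $P_0$. It\^o's formula for $\phi_s(X_s)$ gives the pathwise expression
\[
\log\mathcal E=V(0)t-\phi_t(X_t)-\frac12\int_0^t\omega_s(X_s)^2ds-\frac12\int_0^t\omega_s'(X_s)ds .
\]
The potentials generated by the pair $(\hat\omega,\hat X)$ are $\hat\phi_s=\phi_t(X_t)-\phi_{t-s}(X_t+\cdot)$. So the reversal preserves the first three terms and changes the sign of the last one. Therefore
\[
\mathcal E(\omega,X)=\mathcal E(\hat\omega,\hat X)\,e^{-\xi-\Gamma/2},
\]
where $\xi=\int_0^t\omega'(X_s)ds$ and $\Gamma=-\int_0^t\int_0^tV''(X_s-X_u)\,du\,ds$.

Under $P_0$, conditionally on $X$, the variable $\xi$ is Gaussian with variance $\Gamma$, and its covariance with $\omega(y)$ is $\omega_t(y)-\omega(y)$. By the Cameron--Martin formula, for every measurable $F\ge0$,
\[
\E_0\big[F(\hat\omega,\hat X)\mathcal E(\omega,X)\big]=\E_0\big[(F\mathcal E)(-\omega(X_t+\cdot),\hat X)\big]=\E_0\big[(F\mathcal E)(\omega,X)\big].
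\]
This proves the first claim. Finally, $X_{t+\cdot}-X_t$ solves (\ref{sde}) with initial field $\omega_t(X_t+\cdot)$ and a Brownian motion independent of that field.
\end{proof}

\medskip
For $V(x)=(h-|x|)^+$, the Cameron--Martin energy $\Gamma$ in this proof is formally the $L^2$ modulus $G_t(h)$ of the path $X$.

By a \emph{field} we mean a process $f(x)=\mathbf f(\omega(x+\cdot))$, where $\mathbf f$ is a measurable functional. We write $f_s(x)=\mathbf f(\omega_s(x+\cdot))$ and $\|f\|_n=\|f(0)\|_n$. By Lemma \ref{rev}, $f_s(X_s)$ has the law of $f(0)$. A field is \emph{regular} if $(s,x)\mapsto f_s(x)$ is almost surely of class $C^1$. Primes denote derivatives in $x$.

Let $\hat B_s=\hat X_s-\int_0^s\hat\omega_u(\hat X_u)du$, where $\hat\omega_u=-\hat\phi_u'$. By Lemma \ref{rev}, this is a Brownian motion in the filtration generated by $\hat\omega$ and $\hat X$.

\begin{lemma}\label{fb}
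If $f$ is a regular field with $\|f\|_2<\infty$, then for $0\le s\le t$
\[
\int_0^sf_u'(X_u)du=-\int_0^sf_u(X_u)dB_u-\int_{t-s}^tf_{t-u}(X_{t-u})d\hat B_u .
\]
Consequently $\big\|\sup_{s\le t}|\int_0^sf'_u(X_u)du|\big\|_2\le6\sqrt t\,\|f\|_2$.
\end{lemma}

\begin{proof}
The process $f_u(X_u)$ is continuous and adapted. Its reversal $f_{t-u}(X_{t-u})=\mathbf f(-\hat\omega_u(\hat X_u+\cdot))$ is adapted to the filtration of $\hat B$. Consider the Riemann sums of $f_u(X_u)$ against $X$ on $[0,s]$, and put $A=\int_0^sf_u(X_u)\omega_u(X_u)du$. The sums taken at left endpoints converge in probability to
\[
\int_0^sf_u(X_u)dB_u+A .
\]
Since $\hat\omega_u(\hat X_u)=-\omega_{t-u}(X_{t-u})$, the sums taken at right endpoints converge to
\[
-\int_{t-s}^tf_{t-u}(X_{t-u})d\hat B_u+A .
\]
By regularity, the right sums minus the left sums converge to $\int_0^sf'_u(X_u)du$. This gives the identity, and the estimate follows from Doob's inequality.
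\end{proof}

\medskip
We now construct the averaged scale function. Fix $\e\in(0,1]$, depending only on the bound for $\|V\|$, such that
\begin{equation}\label{eps}
4\e^2\int_\R\tau(u)du\le1 .
\end{equation}
Let $R\ge1$ be a length scale and put $k(u)=\sqrt{(1+u^2)/R}$. Let $W$ be a copy of $\phi$ independent of $(\omega,B)$, denote by $\Et$ the expectation with respect to $W$ alone, and set $\Phi=\phi+W$. For $z\in\R$ define
\[
p_z(x)=\frac{e^{\e(\Phi(x)-k(x-z))}}{\int_\R e^{\e(\Phi(y)-k(y-z))}dy},\qquad F_z(x)=\int_{-\infty}^xp_z(y)dy .
\]
For $a,b\ge0$ let $K(a,b)=\Theta(a)+\Theta(b)-2\Theta(a+b)$, and put
\[
v^z(x)=\e\iint_{y<x<y'}K(x-y,y'-x)\,p_z(y)p_z(y')\,dy\,dy' .
\]
The constant $m/2$ cancels in $K$, so that
\begin{equation}\label{K}
|K(a,b)|=|\sigma(a)+\sigma(b)-2\sigma(a+b)|\le2\tau(a)+2\tau(b),\qquad a,b>0 .
\end{equation}
Since $W$ has stationary increments, and $p_z$ does not change when a constant is added to $\Phi$, the following are fields:
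\begin{align*}
g(x)&=\Et\int_\R\big(F_z(x)-I_{\{z<x\}}\big)dz, & q(x)&=\Et\int_\R p_z(x)dz,\\
r(x)&=-\Et\int_\R k'(x-z)p_z(x)dz, & v(x)&=\Et\int_\R v^z(x)dz .
\end{align*}

We denote by $D_\psi$ the derivative with respect to $\Phi$ in the direction of a bounded function $\psi$. Explicitly,
\begin{align}
D_\psi p_z(x)&=\e\,p_z(x)\Big(\psi(x)-\int_\R\psi(y)p_z(y)dy\Big),\label{Dp}\\
D_\psi F_z(x)&=\e\iint_{y<x<y'}\big(\psi(y)-\psi(y')\big)p_z(y)p_z(y')\,dy\,dy' .\label{DF}
\end{align}

\begin{lemma}\label{basic}
The fields above have the following properties.
\begin{itemize}
\item[(i)] $\|g\|_n\le C_nR$ for all $n\ge1$.
\item[(ii)] $q=1+g'\ge0$, $\ |r|\le R^{-1/2}q$, and $|v|\le2\e\,\tau*q$.
\item[(iii)] The fields $g$, $q$, $v$ and $\sigma*q$ are regular, and their derivatives can be computed under $\Et\int dz$. The fields $q,q',v,v'$ have finite moments of all orders.
\end{itemize}
\end{lemma}

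\begin{proof}
Let $\Xi=\sup_u\big(|\Phi(z+u)-\Phi(z)|-|u|/(2\sqrt R)\big)$. Applying (\ref{gauss}) on the intervals $|u|\le2^jaR$, $j\ge0$, we get $P(\Xi>a\sqrt R/8)\le Ce^{-ca}$ for $a\ge1$. We have $|u|/\sqrt R\le k(u)\le1+|u|/\sqrt R$. Restricting the integral in the denominator of $p_z$ to $|y-z|\le1$ gives
\[
p_z(z+u)\le C\exp\big(2\e\Xi-\e|u|/(2\sqrt R)\big).
\]
On the event $\{\Xi\le a\sqrt R/8\}$, the mass of $p_z$ outside $[z-aR,z+aR]$ is therefore at most $C\sqrt R\,e^{-\e a\sqrt R/4}\le Ce^{-ca}$. It follows that
\[
\E\big|F_z(x)-I_{\{z<x\}}\big|^n\le Ce^{-c|x-z|/R},\qquad n\ge1 .
\]
By Minkowski's inequality,
\begin{equation}\label{mink}
\Big\|\int_\R\big|F_z(x)-I_{\{z<x\}}\big|dz\Big\|_n\le C_nR ,
\end{equation}
where the norm is taken over both $\omega$ and $W$. This proves (i). Part (ii) follows from the definitions, the bound $|k'|\le R^{-1/2}$, and (\ref{K}).

For (iii), let $Q_j=\int_\R\sup_{[j,j+1]}p_z\,dz$ for $j\in\mathbb Z$. Since $|p_z'|\le(1+|\Phi'|)p_z$,
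\[
Q_j\le\exp\Big(1+\sup_{[j,j+1]}|\Phi'|\Big)\int_\R\big(F_z(j+1)-F_z(j)\big)dz .
\]
By (\ref{mink}), the stationary sequence $\Et[(1+\sup_{[j,j+1]}|\Phi'|)Q_j]$ has finite moments of all orders. In particular it is almost surely $O(|j|^{1/2})$.

The function $\Lambda_s$ and its derivatives are bounded, locally uniformly in $s$. Replacing $\phi$ by $\phi_s$ therefore multiplies $p_z$, $F_z$ and $1-F_z$ by bounded factors. Moreover, (\ref{Dp}) and (\ref{DF}) give
\[
|D_\psi p_z|\le2\|\psi\|_\infty\,p_z,\qquad |D_\psi F_z|\le2\|\psi\|_\infty\,F_z(1-F_z).
\]
Finally, we differentiate $v^z$. We have $K(0,b)=-\Theta(b)$ and $K(a,0)=-\Theta(a)$, and $\Theta$ is odd. Hence
\begin{align}
(v^z)'(x)&=\e\iint_{y<x<y'}\big(V(y-x)-V(y'-x)\big)p_z(y)p_z(y')\,dy\,dy'\notag\\
&\qquad-\e\,p_z(x)\int_\R\Theta(y-x)p_z(y)dy\notag\\
&=D_{V(\cdot-x)}F_z(x)+D_{\Theta(\cdot-x)}p_z(x).\label{key}
\end{align}
In particular $|(v^z)'|\le C(p_z+|V|*p_z)$. These bounds and the decay of $V$ and $\tau$ give the moments in (iii). They also justify all the differentiations, and the continuity of the derivatives, by dominated convergence.
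\end{proof}

\medskip
Identity (\ref{key}) is the cancellation behind the following representation.

\begin{proposition}\label{rep}
Let $J=(\frac12-\frac1\e)q+v$. Then
\begin{equation}\label{ito}
d\big(X_s+g_s(X_s)\big)=q_s(X_s)dB_s+(J_s'+r_s)(X_s)ds .
\end{equation}
Consequently, for every $t>0$,
\begin{align}
X_t&=g(0)-g_t(X_t)+\int_0^t(q_s-J_s)(X_s)dB_s\notag\\
&\qquad-\int_0^tJ_{t-s}(X_{t-s})d\hat B_s+\int_0^tr_s(X_s)ds .\label{repr}
\end{align}
\end{proposition}

\begin{proof}
The spatial derivative of $x+g_s(x)$ is $q_s(x)$, and $\partial_s\phi_s=V(\cdot-X_s)$. By It\^o's formula, the martingale part of $X_s+g_s(X_s)$ is the one in (\ref{ito}), and its drift is
\begin{equation}\label{drift}
\Et\int_\R\Big(\frac12p_z'(x)-\phi_s'(x)p_z(x)+D_{V(\cdot-x)}F_z(x)\Big)dz,\qquad x=X_s .
\end{equation}
Here $p_z$ and $F_z$ are built from $\Phi=\phi_s+W$. Since $p_z'(x)=\e(\Phi'(x)-k'(x-z))p_z(x)$, we can write
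\[
-\phi_s'(x)p_z(x)=-\frac1\e p_z'(x)-k'(x-z)p_z(x)+W'(x)p_z(x).
\]
The covariance of $W'(x)$ and $W(y)-W(x)$ is $\Theta(y-x)$. Gaussian integration by parts in $W$, with $\phi_s$ fixed, thus gives
\[
\Et\big[W'(x)p_z(x)\big]=\Et\big[D_{\Theta(\cdot-x)}p_z(x)\big].
\]
We substitute these two identities in (\ref{drift}) and use (\ref{key}). The drift becomes $(\frac12-\frac1\e)q_s'+r_s+v_s'$, evaluated at $X_s$, which proves (\ref{ito}). Formula (\ref{repr}) follows by applying Lemma \ref{fb} to $J$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We estimate the terms of (\ref{repr}) in Steps 1 and 2, and obtain the upper bound in Step 3. Step 4 gives the lower bound, and Step 5 removes the smoothness assumption. Throughout, $S_t=\sup_{s\le t}|X_s|$. This variable is square integrable, because $\|\omega_s(X_s)\|_2^2=V(0)$.

\medskip
\textit{Step 1 } The integrands in (\ref{repr}) are of order $R^{1/4}$.

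\begin{proposition}\label{energy}
For all $R\ge1$ we have $\|q\|_2^2+\|J\|_2^2\le C\sqrt R$.
\end{proposition}

\begin{proof}
By (\ref{ito}), the process $g_s(X_s)$ has diffusion coefficient $q-1$ and drift $J'+r-\omega$. All these fields have finite moments of all orders, and $\E\,g_s(X_s)^2$ does not depend on $s$. It\^o's formula then gives
\[
\E(q-1)^2+2\,\E\big[g\,(J'+r-\omega)\big]=0,
\]
where the fields are evaluated at $0$. By stationarity in $x$, we have $\E q=1$ and
\[
\E[gJ']=-\E[(q-1)J]=-\Big(\frac12-\frac1\e\Big)\E(q-1)^2-\E[(q-1)v].
\]
We arrive at the energy identity
\begin{equation}\label{en}
\frac1\e\,\E(q-1)^2=\E[(q-1)v]+\E[g\omega]-\E[gr].
\end{equation}
By Lemma \ref{basic}(ii) and (\ref{eps}),
\begin{equation}\label{vq}
\|v\|_2\le2\e\|q\|_2\int_\R\tau(u)du\le\frac1{2\e}\|q\|_2 .
\end{equation}
So the first term on the right of (\ref{en}) is at most $\|q\|_2^2/(2\e)$.

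To bound the other two terms we average over $I=[0,R]$. We have
\[
\int_Iq\,dx=R+g(R)-g(0),\qquad \sup_I|g|\le|g(0)|+R+\int_Iq\,dx .
\]
By Lemma \ref{basic}(i), this gives
\begin{equation}\label{mass}
\Big\|\int_Iq\,dx\Big\|_n+\Big\|\sup_I|g|\Big\|_n\le C_nR .
\end{equation}
Hence
\[
|\E[gr]|\le R^{-3/2}\,\E\Big[\sup_I|g|\int_Iq\,dx\Big]\le C\sqrt R .
\]
Next, $\omega=-\phi'$ and $\phi(0)=0$. Integrating by parts on $I$, and using (\ref{gauss}) and (\ref{mass}), we get
\[
|\E[g\omega]|=\frac1R\Big|\E\Big[-g(R)\phi(R)+\int_I\phi\,(q-1)dx\Big]\Big|\le C\sqrt R .
\]
Thus (\ref{en}) yields $\|q\|_2^2-1\le\frac12\|q\|_2^2+C\sqrt R$. Since $\|q\|_2$ is finite, the bound on $q$ follows. The bound on $J$ is then a consequence of (\ref{vq}).
\end{proof}

\medskip
\textit{Step 2 } From now on $t\ge1$ and $R=t^{2/3}$, and we put $a(t)=t^{-2/3}\|S_t\|_2$. The last term of (\ref{repr}) is bounded by $R^{-1/2}\int_0^tq_s(X_s)ds$. This integral has mean $t$. To control its second moment we use the convexity of the normalizing constant of $p_z$.

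\begin{lemma}\label{rem}
We have $\big\|\int_0^tq_s(X_s)ds\big\|_2\le Ct\,(1+a(t))^{7/8}$.
\end{lemma}

\begin{proof}
Since $(\sigma*q)'=mq-V*q$, Lemma \ref{fb} and Proposition \ref{energy} give
\begin{equation}\label{swap}
\Big\|\int_0^t(mq_s-V*q_s)(X_s)ds\Big\|_2\le C\sqrt t\,R^{1/4}\le Ct .
\end{equation}
The functional
\[
M_z(\phi)=\frac1\e\log\int_\R e^{\e(\phi(y)+W(y)-k(y-z))}dy
\]
is convex, and its derivative in the direction $\psi$ is $\int\psi p_z\,dy$. Write $p_{z,s}$ for the density built from $\phi_s$. Then
\[
\int_0^t(V*p_{z,s})(X_s)ds=M_z(\phi_t)-M_z(\phi)\le\int_\R|\Lambda_t|\,p_{z,t}\,dy .
\]
We apply $\Et\int dz$ to both sides. Fubini's theorem applies on the left because $\int_0^t(|V|*q_s)(X_s)ds$ has finite mean. We obtain
\begin{equation}\label{conv}
\int_0^t(V*q_s)(X_s)ds\le\int_\R|\Lambda_t(y)|\,q_t(y)dy .
\end{equation}
As $q\ge0$, (\ref{swap}) and (\ref{conv}) reduce the lemma to an $L^2$ bound for the right side of (\ref{conv}).

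Let $I_j=[jR,(j+1)R]$ for $j\in\mathbb Z$, and define
\[
Z(\omega)=\sup_{j\in\mathbb Z}\,(1+|j|)^{-1/16}\left(\frac1R\int_{I_j}q\,dx+\sup_{y\ne y'\in I_j}\frac{|\phi(y)-\phi(y')|}{R^{1/6}|y-y'|^{1/3}}\right).
\]
By (\ref{mass}) and Kolmogorov's continuity criterion, each moment of the expression in large parentheses is bounded uniformly in $j$ and $R$. Summing its $n$th powers over $j$, with $n>16$, we see that the moments of $Z$ are bounded uniformly in $R$. By Lemma \ref{rev}, the same is true of
\[
\zeta=1+Z(\omega)+Z(\omega_t(X_t+\cdot)).
\]
Put $N=1+S_t/R$ and $\tilde I_j=X_t+I_j$. Then
\begin{equation}\label{qI}
\int_{\tilde I_j}q_t\,dy\le\zeta R\,(1+|j|)^{1/16}.
\end{equation}

If $|j|>4N$, the interval $\tilde I_j$ is at distance at least $|j|R/2$ from the range of $X|_{[0,t]}$. There $|\Lambda_t|\le Ct(|j|R)^{-3}$, by (\ref{hyp}). In view of (\ref{qI}), these intervals contribute at most $C\zeta t$ to the right side of (\ref{conv}).

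If $|j|\le4N$, we use $\Lambda_t=\phi_t-\phi$. For $y,y'\in\tilde I_j$ it gives
\[
|\Lambda_t(y)-\Lambda_t(y')|\le C\zeta N^{1/16}R^{1/6}|y-y'|^{1/3}.
\]
Let $\theta\in(0,1]$. Averaging $y'$ over a subinterval of length $\theta R$ that contains $y$, we get
\[
\sup_{\tilde I_j}|\Lambda_t|\le\frac1{\theta R}\int_{\tilde I_j}|\Lambda_t|\,dy+C\zeta N^{1/16}\theta^{1/3}\sqrt R .
\]
We multiply by (\ref{qI}) and sum over $|j|\le4N$. Since $\int_\R|\Lambda_t|dy\le Ct$ and $R^{3/2}=t$, the total is at most
\[
C\zeta^2N^{1/8}\,t\,\big(\theta^{-1}+N\theta^{1/3}\big).
\]
The choice $\theta=N^{-3/4}$ shows that the right side of (\ref{conv}) is at most $C\zeta^2N^{7/8}t$. By H\"older's inequality,
\[
\|\zeta^2N^{7/8}\|_2\le\|\zeta\|_{32}^2\,\|N\|_2^{7/8}\le C(1+a(t))^{7/8},
\]
which completes the proof.
\end{proof}

\medskip
\textit{Step 3 } We prove the upper bound. Apply Lemma \ref{basic}, Proposition \ref{energy} and Lemma \ref{rem} to the terms of (\ref{repr}). Since $R=\sqrt t\,R^{1/4}=tR^{-1/2}=t^{2/3}$, we find
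\begin{equation}\label{fix}
\|X_t\|_2\le Ct^{2/3}(1+a(t))^{7/8},\qquad t\ge1 .
\end{equation}
Let $S_t'=\sup_{s\le t}|X_{t+s}-X_t|$, which has the same law as $S_t$. Then $S_{2t}\le|X_t|+\max(S_t,S_t')$, and so $\|S_{2t}\|_2\le\|X_t\|_2+\sqrt2\,\|S_t\|_2$. Together with (\ref{fix}) and Young's inequality, this gives
\begin{equation}\label{rec}
a(2t)\le2^{-1/6}a(t)+C(1+a(t))^{7/8}\le2^{-1/12}a(t)+C .
\end{equation}

To bound $a(1)$, consider the regular field $f(x)=\int_0^1(\phi(x+u)-\phi(x))du$. It satisfies
\[
\omega(x)=f'(x)-(\phi(x+1)-\phi(x)),
\]
and both $f(0)$ and $\phi(1)$ have $L^2$ norm at most $\|V\|^{1/2}$. By (\ref{sde}) and Lemma \ref{fb}, $a(1)\le C$. It now follows from (\ref{rec}) that $a(2^j)\le C$ for all $j\ge0$. Since $S_t$ is nondecreasing,
\begin{equation}\label{upper}
\|S_t\|_2\le Ct^{2/3},\qquad t\ge1 .
\end{equation}

\medskip
\textit{Step 4 } For the lower bound, we first show that the polymer cannot stay in a short interval. The reason is that $\Lambda_t$ has total mass $mt$, while it is the difference of two potentials that both satisfy (\ref{gauss}).

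\begin{lemma}\label{range}
There is $\ell_0$, depending only on $m$ and on the bound for $\|V\|$, such that for all $\ell\ge\ell_0$ and $t>0$
\[
P(S_t\le\ell)\le C\exp(-ct^2/\ell^3).
\]
\end{lemma}

\begin{proof}
Let $\ell\ge1$. On the event $\{S_t\le\ell\}$ we have
\[
\int_{-2\ell}^{2\ell}\Lambda_t(y)dy\ge t\,(m-2\tau(\ell)),\qquad |\Lambda_t(2\ell)|\le\|V\|\,t\,\ell^{-3}.
\]
Hence, if $\ell_0$ is large enough and $\ell\ge\ell_0$, on this event
\begin{align*}
\frac{mt}2&\le\int_{-2\ell}^{2\ell}\big(\Lambda_t(y)-\Lambda_t(2\ell)\big)dy\\
&\le8\ell\Big(\sup_{|u|\le2\ell}|\phi(u)|+\sup_{|u|\le3\ell}|\phi_t(X_t+u)-\phi_t(X_t)|\Big).
\end{align*}
By Lemma \ref{rev}, $\phi_t(X_t+\cdot)-\phi_t(X_t)$ has the law of $\phi$. So the claim follows from (\ref{gauss}).
\end{proof}

\medskip
Take $\ell$ to be a small multiple of $t^{2/3}$ in Lemma \ref{range}. We obtain $c_0>0$ and $t_0$ such that $\E S_t\ge c_0t^{2/3}$ for $t\ge t_0$. Now let $t\ge1$, and let $n\ge t_0$ be an integer. We have
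\[
S_{nt}\le\sum_{j=0}^{n-1}|X_{(j+1)t}-X_{jt}|+\max_{0\le j<n}\ \sup_{s\le t}|X_{jt+s}-X_{jt}| .
\]
By the stationarity of the increments and (\ref{upper}),
\[
c_0n^{2/3}t^{2/3}\le n\,\E|X_t|+C\sqrt n\,t^{2/3}.
\]
Fixing $n$ so large that $c_0n^{2/3}\ge2C\sqrt n$, we conclude that $\E|X_t|\ge ct^{2/3}$ for all $t\ge1$. This proves Theorem \ref{thm1} for smooth $V$.

\medskip
\textit{Step 5 } Let $V$ be any Lipschitz, positive definite function satisfying (\ref{hyp}). Take smooth even probability densities $\rho_n$ supported in $[-1/n,1/n]$. Then $\omega*\rho_n$ has covariance $V_n=V*\rho_n*\rho_n$. This kernel is smooth with bounded derivatives, has integral $m$, and satisfies $\|V_n\|\le2\|V\|$ for large $n$.

Almost surely, $\omega*\rho_n\to\omega$ locally uniformly. Also, $V_n'\to V'$ boundedly and almost everywhere. Therefore the densities (\ref{girs}) associated with $(\omega*\rho_n,V_n)$ converge, in $P_0$-probability, to the density associated with $(\omega,V)$. All of them have mean one, because the drifts have at most linear growth. By Scheff\'e's lemma, the laws of $X|_{[0,t]}$ converge in total variation.

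The stationarity of the increments and Lemma \ref{range} pass to the limit. So does (\ref{upper}), by Fatou's lemma, and so does the lower bound on $\E|X_t|$, by uniform integrability. The proof of Theorem \ref{thm1} is complete.

\medskip
\begin{proof}[Proof of Corollary \ref{cor}]
Let $X^T_t=T^{-2/3}X_{Tt}$ and $0<\delta\le1$. If $T\delta\ge1$, then (\ref{main}) and the stationarity of the increments give, for all $A\ge1$ and $\eta>0$,
\[
P\Big(\max_{0\le j\le A/\delta}\ \sup_{s\le\delta}|X^T_{j\delta+s}-X^T_{j\delta}|>\eta\Big)\le CA\,\delta^{1/3}\eta^{-2}.
\]
This proves tightness. The bounds (\ref{main}) pass to any limit by Fatou's lemma and uniform integrability.

Finally, for large $j$, Chebyshev's inequality and Lemma \ref{range} give
\[
P\big(S_{2^j}>j\,2^{2j/3}\big)\le Cj^{-2},\qquad P\big(S_{2^j}\le j^{-1}2^{2j/3}\big)\le Ce^{-cj^3}.
\]
The almost sure statement follows from the Borel--Cantelli lemma and the monotonicity of $S_t$.
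\end{proof}

\begin{thebibliography}{99}

\bibitem{APP} Amit, D. J., Parisi, G. and Peliti, L. Asymptotic behavior of the ``true'' self-avoiding walk. \emph{Phys. Rev. B} \textbf{27} (1983), 1635--1645.

\bibitem{Br} Brox, T. A one-dimensional diffusion process in a Wiener medium. \emph{Ann. Probab.} \textbf{14} (1986), 1206--1218.

\bibitem{CLMR} Chen, X., Li, W. V., Marcus, M. B. and Rosen, J. A CLT for the $L^2$ modulus of continuity of Brownian local time. \emph{Ann. Probab.} \textbf{38} (2010), 396--438.

\bibitem{DR} Durrett, R. T. and Rogers, L. C. G. Asymptotic behavior of Brownian polymers. \emph{Probab. Theory Related Fields} \textbf{92} (1992), 337--349.

\bibitem{HN} Hu, Y. and Nualart, D. Stochastic integral representation of the $L^2$ modulus of Brownian local time and a central limit theorem. \emph{Electron. Commun. Probab.} \textbf{14} (2009), 529--539.

\bibitem{LZ} Lyons, T. J. and Zheng, W. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} \textbf{157--158} (1988), 249--271.

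\bibitem{NRW} Norris, J. R., Rogers, L. C. G. and Williams, D. Self-avoiding random walk: a Brownian motion model with local time drift. \emph{Probab. Theory Related Fields} \textbf{74} (1987), 271--287.

\bibitem{Pi} Pietronero, L. Critical dimensionality and exponent of the ``true'' self-avoiding walk. \emph{Phys. Rev. B} \textbf{27} (1983), 5887--5889.

\bibitem{TTV} Tarr\`es, P., T\'oth, B. and Valk\'o, B. Diffusivity bounds for 1D Brownian polymers. \emph{Ann. Probab.} \textbf{40} (2012), 695--713.

\bibitem{T} T\'oth, B. The ``true'' self-avoiding walk with bond repulsion on $\mathbb Z$: limit theorems. \emph{Ann. Probab.} \textbf{23} (1995), 1523--1556.

\bibitem{TV} T\'oth, B. and Vet\H{o}, B. Continuous time ``true'' self-avoiding random walk on $\mathbb Z$. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} \textbf{8} (2011), 59--75.

\bibitem{TW} T\'oth, B. and Werner, W. The true self-repelling motion. \emph{Probab. Theory Related Fields} \textbf{111} (1998), 375--452.

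\end{thebibliography}

\end{document}
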